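# The conductivity of supercritical percolation is analytic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the effective conductivity of Bernoulli bond percolation on $\mathbb Z^d$, $d\ge2$, and the diffusivity of the variable-speed random walk on the infinite cluster, are real-analytic on the whole interval $(p_c,1]$. More generally, the effective conductivity of an i.i.d. network is an analytic function of the law of the conductances whenever positive conductances are supercritical and infinite conductances are subcritical. No ellipticity or moment condition is needed. The method also gives analyticity of homogenized coefficients in the intensity of a Poisson process, and in the temperature of an Ising-distributed medium throughout the high-temperature phase. The key fact is that the expected Dirichlet energy keeps a nonnegative real part when the probabilities are made slightly complex.

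## 1. Introduction

### 1.1 The problem and previous results

Let $d\ge 2$. Let $\mathbb B$ be the set of edges $e=(x,x+e_k)$ of $\mathbb Z^d$, and write $\nabla_eu=u(x+e_k)-u(x)$. Give the edges i.i.d. conductances $c_e\ge0$ with law $\mu$. If $\mu$ has bounded support, the *effective conductivity* is

$$\sigma(\mu)=\inf_\phi\sum_{k=1}^d\mathbb E\Big[c_{(0,e_k)}\big(\mathbf 1_{k=1}+\phi(\tau_{e_k}c)-\phi(c)\big)^2\Big],\tag{1}$$

where $\tau_x$ is the shift and $\phi$ ranges over bounded measurable functions. For a general law on $[0,\infty]$, we define $\sigma(\mu)$ as the increasing limit, as $N\to\infty$, of the effective conductivities of $c\wedge N$. Bernoulli percolation corresponds to $\sigma(p):=\sigma((1-p)\delta_0+p\delta_1)$. We write $p_c$ for its critical parameter.

The cluster expansions of effective coefficients, whose first term is the Clausius–Mossotti formula, are Taylor series in parameters of the law of the medium. Their convergence is known in non-degenerate settings. Golden [Go] treated lattice networks with two positive conductances. Duerinckx and Gloria [DG1] proved analyticity for i.i.d. Bernoulli perturbations of any stationary ergodic medium, assuming uniform ellipticity and bounded overlap of the inclusions. They later treated rigid inclusions under a uniform separation condition [DG3].

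The paper [DG1] (Introduction and Remark 2.7) names three cases that its analyticity theorem does not cover.

1. **Percolation.** Kozlov [Ko] obtained the first derivative at $p=1$ in the site model and asked about differentiability in $p$. Smoothness was announced in [DG1]. Gu and Zhao [GZ] proved that $\sigma(p)$ is $C^\infty$ on $(p_c,1]$ and asked whether it is analytic. The corresponding question of Kesten for the percolation probability $\theta(p)$ was settled by Georgakopoulos and Panagiotis [GP].
2. **Overlapping Poisson inclusions.** The best known result is Gevrey regularity of order 2 in the intensity [DG2].
3. **Correlated perturbations.** It is asked in [DG1] how far the independence of the Bernoulli variables can be relaxed.

We prove analyticity in the first two cases, and for a large class of correlated media.

### 1.2 Results

Analyticity at an endpoint of an interval means holomorphic extension to a full complex neighbourhood of that point.

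**Theorem 1.** *For every $d\ge2$, the function $p\mapsto\sigma(p)$ is real-analytic on $(p_c,1]$. So is the diffusivity of the variable-speed random walk on the infinite cluster.*

Since $\sigma$ vanishes below $p_c$, the critical point is its only singularity in $[0,1]$. In particular, the expansion in the density of insulating bonds has a positive radius of convergence. We do not study the behaviour as $p\downarrow p_c$; see [GHL] for this in high dimensions.

Theorem 1 comes from a statement about all laws. Let $\|\cdot\|$ be the total variation norm. A *complex probability* is a complex measure of total mass one. Let $\mathcal N(\mu,r)$ be the set of complex probabilities $\nu$ with $\|\nu-\mu\|<r$.

**Theorem 2.** *Let $\mu$ be a probability measure on $[0,\infty]$ such that*

$$\mu((0,\infty])>p_c\qquad\text{and}\qquad\mu(\{\infty\})<p_c.\tag{2}$$

*Then $0<\sigma(\mu)<\infty$. Moreover, for some $r>0$, the function $\sigma$ extends from the probability measures in $\mathcal N(\mu,r)$ to a holomorphic function on $\mathcal N(\mu,r)$ with nonnegative real part.*

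For example, the conductivity of the conductor–superconductor mixture $(1-p)\delta_1+p\delta_\infty$ is analytic on $[0,p_c)$.

The next two results concern coefficient fields $a$ on $\mathbb R^d$ with values in the set $\mathcal M_\lambda$ of symmetric matrices with spectrum in $[\lambda,1]$, where $\lambda>0$. We write $A_{\rm hom}$ for the homogenized matrix.

**Theorem 3.** *Let $\mathcal X$ be a Poisson process of intensity $\rho$ on $\mathbb R^d$ with i.i.d. marks, and let $\zeta$ be an independent stationary ergodic environment. Let $a(x)=\mathsf A\big(\tau_x\zeta,(\mathcal X-x)|_{B_1}\big)$, where $B_1$ is the unit ball and $\mathsf A$ is any measurable map into $\mathcal M_\lambda$. Then $\rho\mapsto A_{\rm hom}$ extends holomorphically to $\{z\in\mathbb C:\operatorname{dist}(z,[0,\infty))<r\}$, for some $r=r(d,\lambda)>0$.*

For correlated media, consider a probabilistic cellular automaton

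$$s_{t+1}(x)=f\big((s_t(x+y),w_t(x+y))_{|y|_\infty\le R}\big),\qquad x\in\mathbb Z^d.$$

The spins $s_t(x)$ take finitely many values, and the noise variables $w_t(x)$ are i.i.d. with law $\pi$ on a finite set. Let $\gamma_\pi(L)$ be the probability that $s_L(0)$ is a nonconstant function of the initial configuration $s_0$. A spin configuration $s$ defines a medium by $a(x+y)=\mathsf A_{s(x)}(y)$ for $x\in\mathbb Z^d$ and $y\in[0,1)^d$, where the $\mathsf A_s$ are fixed measurable maps into $\mathcal M_\lambda$.

**Theorem 4.** *Suppose that $L^d\gamma_\pi(L)\to0$. Then for all noise laws near $\pi$ the automaton has a unique stationary law. The homogenized matrix of this stationary medium extends holomorphically, as a function of the noise law, to some $\mathcal N(\pi,r)$.*

*In particular, if $s$ is distributed as the Ising model at inverse temperature $\beta$, then $\beta\mapsto A_{\rm hom}$ is analytic on $[0,\beta_c)$.*

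### 1.3 Method

The proofs in [DG1, DG2, GZ] estimate derivatives order by order. We show instead that finite-volume approximations have nonnegative real part on a complex neighbourhood that does not depend on the volume. Montel's theorem then gives analyticity.

The starting point is classical [Bg, GoP]: the energy is holomorphic in the *conductances*, and has nonnegative real part when they have positive real part. By Harnack's inequality, this property survives averaging one variable against a *complex probability* close to a point mass. The averaging can therefore be repeated for any number of variables without loss.

How close the complex probability must be depends on the ellipticity contrast, which is infinite for percolation. To overcome this, we write the complex product measure exactly as a *positive* mixture of simpler measures. Each of these consists of a background that is well connected everywhere, together with separated defects of exponentially small complex weight. An extension lemma shows that the effective contrast of a defect is only polynomial in its size.

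## 2. Positivity under complex probabilities

All measurable spaces are standard Borel. We use Harnack's inequality in the following form: if $\varphi$ is holomorphic on the unit disc and $\operatorname{Re}\varphi\ge0$, then

$$|\varphi(z)-\varphi(0)|\le\frac{2|z|}{1-|z|}\operatorname{Re}\varphi(0).\tag{3}$$

**Definition.** A function $F$ on $\Sigma_1\times\dots\times\Sigma_k$ is an *energy with contrasts* $K_1,\dots,K_k\ge1$ if

$$F(s_1,\dots,s_k)=\inf_{f\in g+V}\Big(q_0(f_0)+\sum_{j=1}^kq_j^{s_j}(f_j)\Big),$$

where:

- $H=H_0\oplus\dots\oplus H_k$ is a separable real Hilbert space, $g\in H$, and $V\subset H$ is a linear subspace;
- $q_0$ and $q_j^s$ are bounded nonnegative quadratic forms on $H_0$ and $H_j$, and $s\mapsto q_j^s(f_j)$ is measurable;
- $q_j^s\le K_j\,q_j^{s'}$ for all $s,s'\in\Sigma_j$.

This property is preserved if each variable is composed with a measurable map.

In this section, distances in $\mathbb Z^d$ are $\ell^\infty$ distances. Given $K\ge1$, put

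$$m=3^d,\qquad\Delta=(8m+21)^d,\qquad\varepsilon=\tfrac13(3K)^{-\Delta}.\tag{4}$$

**Theorem 5.** *Let $I\subset\mathbb Z^d$ be finite, and let $P=\bigotimes_{i\in I}P_i$ be a product probability on $\Omega=\prod_{i\in I}\Omega_i$. Let $F:\Omega\to[0,\infty)$ be bounded and measurable. For $x\in\mathbb Z^d$, let $\mathcal B_x\subset\Omega$ be an event that depends only on the coordinates within distance $1$ of $x$. Assume the following.*

*(a) $P(\mathcal B_x)<(\varepsilon/m)^m$ for every $x$.*

*(b) Let $\omega^0\notin\bigcup_x\mathcal B_x$, and let $X_1,\dots,X_k\subset I$ be nonempty sets at mutual distance greater than $10$. When the coordinates outside $\bigcup_jX_j$ are frozen at $\omega^0$, the function $F$ is an energy in the variables $\omega_{X_1},\dots,\omega_{X_k}$, with contrasts $K^{|X_1|},\dots,K^{|X_k|}$.*

*Then $\operatorname{Re}\int F\,d\bigotimes_iQ_i\ge0$ for all complex probabilities $Q_i$ with $\|Q_i-P_i\|\le\varepsilon$.*

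Note that $\varepsilon$ does not depend on $I$. The proof uses three lemmas.

**Lemma 6 (complex averaging).** *Let $F$ be an energy with contrasts $K_j$. Let $o_j\in\Sigma_j$, and let $\nu_j$ be complex measures on $\Sigma_j$ of total mass zero with $\|\nu_j\|\le1/K_j$. Then $\operatorname{Re}\int F\,d\bigotimes_j(\delta_{o_j}+\nu_j)\ge0$.*

*Proof.* For fixed $j$, the forms $q_j^s$ have the same kernel and define equivalent seminorms. We quotient by the kernels, complete, and replace $V$ by the closure of its image. This does not change $F$. We may therefore assume that $V$ is closed and that $q_0$ and $q_j^{o_j}$ are the squared norms of $H_0$ and $H_j$. Then $q_j^s(f)=\langle T_j^sf,f\rangle$ for self-adjoint operators with $K_j^{-1}\le T_j^s\le K_j$ and $T_j^{o_j}=\mathrm{Id}$.

Complexify all spaces, and let $\mathsf P$ be the orthogonal projection onto $V$. Let $\mathcal A_j$ be the open set of bounded operators $T_j$ on $H_j$ such that $T_j+T_j^*$ is bounded below by a positive constant. For $T=\mathrm{Id}\oplus T_1\oplus\dots\oplus T_k$ with $T_j\in\mathcal A_j$, the operator $\mathsf PT|_V$ is invertible by the Lax–Milgram lemma. Set

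$$f_T=g-(\mathsf PT|_V)^{-1}\mathsf PTg,\qquad G_0(T_1,\dots,T_k)=\langle Tf_T,g\rangle .$$

The function $G_0$ is holomorphic. Since $Tf_T\perp V$, we have $G_0=\langle Tf_T,f_T\rangle$, so $\operatorname{Re}G_0\ge0$. When $T_j=T_j^{s_j}$ for all $j$, the vector $f_T$ is the minimizer, so $G_0=F(s_1,\dots,s_k)$.

Define successively

$$G_j(T_{j+1},\dots,T_k)=\int G_{j-1}(T_j^s,T_{j+1},\dots,T_k)\,(\delta_{o_j}+\nu_j)(ds).$$

The integrands are measurable, as one sees by expanding the inverse in a Neumann series. They are locally bounded uniformly in $s$, so each $G_j$ is holomorphic. We show by induction that $\operatorname{Re}G_j\ge0$. The case $j=k$ is the lemma.

Fix $s$ and $T_{j+1},\dots,T_k$. Let $\kappa=K_j+1$ and $X=(T_j^s-\kappa^{-1})/(\kappa-\kappa^{-1})$, so that $0\le X\le \mathrm{Id}$. For $\operatorname{Re}w>0$, the operator

$$T(w)=wX+w^{-1}(\mathrm{Id}-X)$$

belongs to $\mathcal A_j$. Also $T(1)=\mathrm{Id}$ and $T(\kappa)=T_j^s$. Apply (3) to $G_{j-1}(T(w),T_{j+1},\dots)$ in the variable $z=(w-1)/(w+1)$. This gives

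$$|G_{j-1}(T_j^s,\dots)-G_{j-1}(\mathrm{Id},\dots)|\le K_j\operatorname{Re}G_{j-1}(\mathrm{Id},\dots).$$

Since $\nu_j$ has mass zero, it follows that $\operatorname{Re}G_j\ge(1-K_j\|\nu_j\|)\operatorname{Re}G_{j-1}(\mathrm{Id},\dots)\ge0$. ∎

The next lemma is in the spirit of the convex decomposition of high-temperature quantum Gibbs states in [BLMT].

**Lemma 7 (separating the defects).** *Consider a graph on a finite set $I$ with degrees at most $\Delta$, and write $x^S=\prod_{i\in S}x_i$. The polynomial $\prod_{i\in I}(1+x_i)$ is a convex combination of polynomials*

$$\prod_j\big(1+b_jx^{S_j}\big),$$

*in each of which the sets $S_j$ are nonempty and disjoint, no edge joins two different $S_j$, and $0\le b_j\le3^{\Delta|S_j|}$.*

*Proof.* Start from the given product and process the edges one at a time. In every term in which the current edge joins two different sets, apply to the two corresponding factors the identity

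$$(1+X)(1+Y)=\tfrac13(1+3X)+\tfrac13(1+3Y)+\tfrac13(1+3XY).$$

Sets are only deleted or merged, so a processed edge never again joins two different sets.

Let $\deg'(i)$ be the number of processed edges at $i$. Each new factor $3$ is attached to a set containing an endpoint of the current edge. By induction, the coefficient of a set $S$ is at most $3^{\sum_{i\in S}\deg'(i)}\le3^{\Delta|S|}$. ∎

The third lemma turns both the bad events and the complex perturbation into small independent defects. Keeping the conditional probabilities of bad events small is an idea from Beck's approach to the local lemma [Be].

**Lemma 8 (removing the bad events).** *Assume (a), and let $Q_i$ be as in Theorem 5. Put $\Sigma_i=\{0,1\}\sqcup\Omega_i$. There are complex measures $\nu_i$ on $\Sigma_i$ of mass zero with $\|\nu_i\|\le3\varepsilon$, and a measurable map $\Phi:[0,1]^I\times\prod_i\Sigma_i\to\Omega$, such that:*

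1. *$\Phi$ maps $dU\otimes\bigotimes_i(\delta_0+\nu_i)$ to $\bigotimes_iQ_i$, where $dU$ is Lebesgue measure;*
2. *$\Phi_i(U,\eta)$ depends on $\eta$ only through the coordinates within distance $2m$ of $i$;*
3. *$\Phi(U,0)\notin\bigcup_x\mathcal B_x$ for almost every $U$.*

*Proof.* Colour $\mathbb Z^d$ with colours $1,\dots,m$ according to residues modulo $3$. Each window $x+\{-1,0,1\}^d$ contains one site of each colour. Let $h_x^k(\omega)$ be the integral of $\mathbf 1_{\mathcal B_x}$ over the coordinates of colour greater than $k$. Thus $h_x^0=P(\mathcal B_x)$ and $h_x^m=\mathbf 1_{\mathcal B_x}$.

Let $i\in I$ have colour $k$. Its *parents* are the sites of $I$ of lower colour within distance $2$. Given the values at the parents, call a value $\omega_i$ *safe* if

$$h_x^k\le(m/\varepsilon)\,h_x^{k-1}\quad\text{for all $m$ sites $x$ within distance $1$ of $i$.}$$

This condition involves only $\omega_i$ and the values at the parents. Since $\int h_x^k\,dP_i=h_x^{k-1}$, Markov's inequality gives $P_i(\text{safe})\ge1-\varepsilon$. Hence

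$$P_i=(1-\varepsilon)P_i^0+\varepsilon P_i^1,$$

where $P_i^0=P_i(\,\cdot\mid\text{safe})$ and $P_i^1$ are probability kernels depending on the values at the parents. Realize each kernel as a measurable function of these values and of a uniform variable $U_i$.

Define the coordinates $\Phi_i$ in order of increasing colour. If $\eta_i\in\{0,1\}$, use $U_i$ to sample $\Phi_i$ from $P_i^{\eta_i}$, given the values of $\Phi$ at the parents. If $\eta_i\in\Omega_i$, set $\Phi_i=\eta_i$. Property 2 holds because there are $m$ colours. Let

$$\nu_i=\varepsilon(\delta_1-\delta_0)+(Q_i-P_i),$$

where the last term lives on $\Omega_i\subset\Sigma_i$. Whatever the values at the parents, the image of $dU_i\otimes(\delta_0+\nu_i)$ is

$$(1-\varepsilon)P_i^0+\varepsilon P_i^1+Q_i-P_i=Q_i.$$

Integrating in order of decreasing colour gives property 1.

If $\eta=0$, then almost surely every value is safe. Also $h_x^k=h_x^{k-1}$ when the site of colour $k$ in the window of $x$ is not in $I$. Therefore $\mathbf 1_{\mathcal B_x}\le(m/\varepsilon)^mP(\mathcal B_x)<1$, which is property 3. ∎

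*Proof of Theorem 5.* By Lemma 8, it suffices to fix $U$ with $\omega^0:=\Phi(U,0)\notin\bigcup_x\mathcal B_x$ and to prove that

$$\operatorname{Re}\int F(\Phi(U,\eta))\bigotimes_i(\delta_0+\nu_i)(d\eta)\ge0.$$

Join two sites of $I$ if their distance is at most $4m+10$. The degrees are at most $\Delta$. Apply Lemma 7, and then the linear map that sends $x^S$ to $\bigotimes_{i\in S}\nu_i\otimes\bigotimes_{i\notin S}\delta_0$. This expresses the product measure as a convex combination of measures

$$\bigotimes_j\Big(\delta_0^{\otimes S_j}+b_j\bigotimes_{i\in S_j}\nu_i\Big)\otimes\bigotimes_{i\notin\bigcup_jS_j}\delta_0,\tag{5}$$

with the $S_j$ at mutual distance greater than $4m+10$.

Fix one such measure. Let $X_j$ be the set of sites of $I$ within distance $2m$ of $S_j$. These sets are at mutual distance greater than $10$, and $|X_j|\le\Delta|S_j|$.

If $\eta$ vanishes outside $\bigcup_jS_j$, then $\Phi(U,\eta)$ equals $\omega^0$ outside $\bigcup_jX_j$, and its restriction to $X_j$ depends only on $\eta_{S_j}$. By (b), $F\circ\Phi$ is an energy in the variables $\eta_{S_j}$ with contrasts $K^{\Delta|S_j|}$. The measure $b_j\bigotimes_{i\in S_j}\nu_i$ has mass zero and norm at most

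$$(3^\Delta\cdot3\varepsilon)^{|S_j|}=K^{-\Delta|S_j|}.$$

By Lemma 6, the integral of $F\circ\Phi$ against (5) has nonnegative real part. ∎

We pass to limits with the following form of Vitali's theorem.

**Lemma 9.** *Let $\mu$ be a probability measure, and let $f_n$ be holomorphic on $\mathcal N=\mathcal N(\mu,r)$ with $\operatorname{Re}f_n\ge0$. Then*

$$|f_n(\nu)-f_n(\mu)|\le\frac{2\|\nu-\mu\|}{r-\|\nu-\mu\|}\operatorname{Re}f_n(\mu)\qquad(\nu\in\mathcal N).\tag{6}$$

*If $f_n$ has a finite limit at every probability measure in $\mathcal N$, then $f_n$ converges on $\mathcal N$ to a holomorphic function.*

*Proof.* Inequality (6) is (3) on a complex line through $\mu$. If $f_n(\mu)$ converges, (6) gives a uniform bound on every smaller ball.

By the Jordan decomposition, any $\nu\in\mathcal N$ lies in the image of a map $\Psi(z)=\mu+\sum_{l=1}^4z_l(\mu_l-\mu)$, where the $\mu_l$ are probability measures. The set $\Psi^{-1}(\mathcal N)\subset\mathbb C^4$ is open and convex, and $\Psi(z)$ is a probability measure for all small $z_l\ge0$. By Montel's theorem and the identity theorem, $f_n\circ\Psi$ converges on $\Psi^{-1}(\mathcal N)$. Hence $f_n(\nu)$ converges. A pointwise limit of locally uniformly bounded holomorphic functions is holomorphic. ∎

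## 3. Geometry of a supercritical network

In this section, distances between vertices are graph distances. We write $B(x,r)$ for the ball, $D^r$ for the $r$-neighbourhood of a set $D$, and $\mathbb B(D)$ for the edges with both ends in $D$. We use two results on Bernoulli percolation with parameter $q$.

- **Subcritical decay** (Menshikov, Aizenman–Barsky; see [Gr, Theorem 5.4]). If $q<p_c$, the probability that a given vertex is connected to distance $n$ decays exponentially in $n$.
- **Local existence and uniqueness** [CMT, Proposition 1.3]. If $q>p_c$ and $n$ is large enough, the following holds with probability at least $1-e^{-\sqrt n}$. An open path joins $B(y,n/10)$ to the boundary of $B(y,n)$, and at most one cluster of $B(y,n/2)$ joins $B(y,n/5)$ to the boundary of $B(y,n/2)$.

### 3.1 Good vertices

We first make the second result uniform in $q$ by a standard renormalization. Call a vertex *long* at scale $L$ if an open path joins it to a vertex at distance $L$. Every vertex of a connected open set of diameter at least $2L$ is long. Let $\mathcal U_L(x)$ be the event that:

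- every ball $B(y,L)$ with $y\in B(x,4L)$ contains a long vertex;
- any two long vertices of $B(x,5L)$ are joined by an open path in $B(x,11L)$.

This event depends only on $\mathbb B(B(x,11L))$. Let $\beta_L(q)$ be the probability that it fails. From now on, $L$ belongs to the sequence $L_k=(200d)^k$.

**Lemma 10.** *If $p>p_c$, then $\sup_{q\in[p,1]}\beta_L(q)$ decays faster than any power of $L$.*

*Proof.* Suppose that the event from [CMT], with $n=3L/2$, holds at every $y\in B(x,5L)$. Let $z(y)$ be the starting point of the path it provides; this vertex is long. By uniqueness, $z(y)$ is joined within $B(y,n/2)$ to $z(y')$ for each neighbour $y'\in B(x,5L)$, and to $y$ itself if $y$ is long. So $\mathcal U_L(x)$ holds. Thus $\beta_L(q)$ decays faster than any power of $L$ for each fixed $q>p_c$.

Next let $L'=200dL$. We claim that

$$\beta_{L'}(q)\le|B(0,11L')|^2\beta_L(q)^2.\tag{7}$$

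The events $\mathcal U_L(y)$ and $\mathcal U_L(y')$ are independent when $y$ and $y'$ are at distance greater than $22L$. So it suffices to prove $\mathcal U_{L'}(x)$ assuming that $\mathcal U_L(y)$ holds for all $y\in B(x,11L')\setminus Z$, where $Z$ is a translate of $[-22L,22L]^d$. The cube $Z$, together with the layer of vertices surrounding it, has diameter less than $L'/4$.

For each $y\in B(x,9L')\setminus Z$, choose $z(y)\in B(y,L)$ long at scale $L$. For neighbouring $y$ and $y'$, these vertices are joined by an open path in $B(x,11L')$. Any two vertices of $B(x,8L')\setminus Z$ are linked by a lattice path in $B(x,9L')\setminus Z$, obtained by going around $Z$. Hence all the $z(y)$ with $y\in B(x,8L')\setminus Z$ belong to one cluster $\mathcal C$ of $B(x,11L')$.

This cluster comes within $L'/2$ of every vertex of $B(x,7L')$, which gives the first condition of $\mathcal U_{L'}(x)$. If $v\in B(x,5L')$ is long at scale $L'$, its path to distance $L'$ contains a vertex $y\notin Z$. This $y$ is long at scale $L$, so it is joined to $z(y)$. Hence $v\in\mathcal C$. This gives the second condition and proves (7).

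Put $g_k(q)=L_k^{3d}\beta_{L_k}(q)$. By (7), $g_{k+1}\le g_k^2$ for $k\ge k_0(d)$. The sets $\{q:g_k(q)<1/2\}$, $k\ge k_0$, are therefore increasing. They are open and cover $[p,1]$, so one of them, with index $k_1$, contains $[p,1]$. Then $g_k\le2^{-2^{k-k_1}}$ on $[p,1]$ for $k\ge k_1$. ∎

Fix $\mu$ satisfying (2). Choose $0<\alpha\le1<M<\infty$ such that

$$p:=\mu([\alpha,\infty])>p_c,\qquad\mu([M,\infty])<p_c.$$

For $t>0$, the terms *$t$-path*, *$t$-cluster* and *$t$-long* refer to the configuration whose open edges are those with conductance at least $t$. A vertex $x$ is *good* if:

- **(G1)** $x$ is not $M$-long;
- **(G2)** $B(x,L)$ contains an $\alpha$-long vertex;
- **(G3)** for every $t\in(0,\alpha]$, any two $t$-long vertices of $B(x,2L)$ are joined by a $t$-path in $B(x,11L)$.

Goodness depends only on the conductances in $\mathbb B(B(x,11L))$. It is unchanged if $c$ is replaced by $c\wedge N$ with $N\ge M$.

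Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. Let $\hat c$ be equal to $c$ on $\mathbb B(\Lambda_n)$ and to $1$ on all other edges.

**Lemma 11.** *The probability that $x$ is not good for $\hat c$ decays faster than any power of $L$, uniformly in $x$ and $n$.*

*Proof.* Sample $c$ on all of $\mathbb B$. Since $M>1$, subcritical decay handles (G1).

Let $\omega_t=\{e:c_e\ge t\}$. For $t\in(0,\alpha]$, the restriction of $\omega_t$ to $B(x,11L)$ equals that of $\omega_\alpha$, or that of $\omega_{c_e}$ for some edge $e$ of this ball with $0<c_e<\alpha$. Given $c_e=t<\alpha$, the configuration $\omega_t$ is Bernoulli percolation with a parameter $q\ge p$, conditioned on $e$ being open. Hence the probability that $\mathcal U_L(x)$ fails for some $\omega_t$ with $t\in(0,\alpha]$ is at most

$$\big(1+p^{-1}|\mathbb B(B(x,11L))|\big)\sup_{q\ge p}\beta_L(q).$$

By Lemma 10, it remains to deduce (G2) and (G3) for $\hat c$ when all these $\omega_t$ satisfy $\mathcal U_L(x)$.

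Since $t\le1$, we have $\{\hat c\ge t\}\supset\omega_t$. This gives (G2). For (G3), it suffices to join each vertex $v\in B(x,2L)$ that is $t$-long for $\hat c$ to a long vertex of $\omega_t$, by a $t$-path of $\hat c$ inside $B(x,5L)$.

Follow the path from $v$ until it first reaches distance $L$. If it stays in $\Lambda_n$, then $v$ itself is long for $\omega_t$. Otherwise it visits some $v'\in B(x,3L)\setminus\Lambda_n$. Move $L$ steps from $v'$ away from $\Lambda_n$, along a coordinate $k$ with $|v'_k|>n$. We reach $y\in B(x,4L)$ with $B(y,L)\cap\Lambda_n=\varnothing$. This ball contains a long vertex of $\omega_t$. All edges of the ball and of the segment from $v'$ to $y$ have $\hat c=1$, so we have the required path. ∎

### 3.2 The extension lemma

The next lemma compares the two extreme ways of filling a region $D$: with an insulator and with a perfect conductor. The set $D$ need not be connected, and it may enclose other regions. The use of unit squares in the proof is the cycle-space argument familiar from [Ti].

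**Lemma 12.** *Let $c\in[0,\infty)^{\mathbb B}$ be such that every vertex is good. Let $D\subset\mathbb Z^d$ be finite and put $\mathcal E=\mathbb B(D^{25L})$. For every $u:\mathbb Z^d\to\mathbb R$ there is $w:\mathbb Z^d\to\mathbb R$ with $\nabla w=0$ on $\mathbb B(D)$, $\nabla w=\nabla u$ outside $\mathcal E$, and*

$$\sum_{e\in\mathcal E}c_e(\nabla_ew)^2\le\Big(1+\frac M\alpha|\mathcal E|^2\Big)\sum_{e\in\mathcal E\setminus\mathbb B(D)}c_e(\nabla_eu)^2.$$

*Proof.* Write $\mathcal E'=\mathcal E\setminus\mathbb B(D)$ and $\mathcal D=\sum_{e\in\mathcal E'}c_e(\nabla_eu)^2$.

*Step 1: choosing a cut.* Call a $t$-cluster *small* if its diameter is less than $2L$. Let $A$ be the union, over all $t>0$, of the small $t$-clusters that meet $D^{12L}$. Each single vertex is a $t$-cluster for large $t$. Hence

$$D^{12L}\subset A\subset D^{14L-1}.$$

Let $\partial A$ be the edge boundary of $A$. For $e\in\partial A$, let $y_e$ be its endpoint outside $A$. All edges of $B(y_e,11L)$ belong to $\mathcal E'$.

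We claim that if $e\in\partial A$ and $t=c_e>0$, then $y_e$ is $t$-long. The other endpoint of $e$ lies in a small $t'$-cluster that meets $D^{12L}$. This cluster does not contain $y_e$, so $t<t'$. It is therefore contained in the $t$-cluster of $y_e$. So the $t$-cluster of $y_e$ meets $D^{12L}$, and it is not small because $y_e\notin A$. This proves the claim. By (G1), it also follows that $c_e<M$.

*Step 2: the values of $u$ along the cut.* Partition $\partial A$ into classes $\Pi_a$, using the equivalence relation generated by lying on a common unit square. By (G2), choose an $\alpha$-long vertex $z_e\in B(y_e,L)$ for each $e\in\partial A$. For each class $\Pi_a$, let $z_a$ be one of the vertices $z_e$ with $e\in\Pi_a$.

If $e,e'\in\partial A$ lie on a common square, then $z_e,z_{e'}\in B(y_e,2L)$. By (G3), they are joined by an $\alpha$-path in $\mathcal E'$. If $c_e>0$, Step 1 and (G3) show that $y_e$ is joined to $z_e$ by a $(c_e\wedge\alpha)$-path in $\mathcal E'$.

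So for $e\in\Pi_a$ with $c_e>0$, there is a self-avoiding $(c_e\wedge\alpha)$-path in $\mathcal E'$ from $y_e$ to $z_a$. By the Cauchy–Schwarz inequality,

$$c_e\big(u(y_e)-u(z_a)\big)^2\le\frac{c_e}{c_e\wedge\alpha}\,|\mathcal E|\,\mathcal D\le\frac M\alpha\,|\mathcal E|\,\mathcal D.\tag{8}$$

*Step 3: constructing $w$.* Each unit square meets at most one class. So the edge field $\mathbf 1_{\Pi_a}\nabla\mathbf 1_A$ has zero circulation around every unit square, and it equals $\nabla h_a$ for some $h_a:\mathbb Z^d\to\mathbb R$. Set

$$w=u\,\mathbf 1_{A^c}+\sum_au(z_a)h_a.$$

On edges with both ends in $A$ we have $\nabla w=0$. On edges with no end in $A$ we have $\nabla w=\nabla u$. For $e\in\Pi_a$ we have $|\nabla_ew|=|u(y_e)-u(z_a)|$. Summing (8) over the edges of $\partial A\subset\mathcal E$ with $c_e>0$ completes the proof. ∎

## 4. Proof of Theorems 1 and 2

Let $\Lambda_n'=\Lambda_{n+\lceil\sqrt n\rceil}$, and let $\mathbb B_n$ be the set of edges with at least one end in $\Lambda_n'$. For finite conductances, define

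$$E_n(c)=\min\Big\{\sum_{e\in\mathbb B_n}\hat c_e(\nabla_eu)^2:\ u(x)=x_1\text{ for }x\notin\Lambda_n'\Big\}.$$

This is the usual cell problem, surrounded by a thin layer of unit conductances. The next lemma is standard, but we prove it because of this layer. It also shows that the limit defining $\sigma$ for unbounded laws is increasing.

**Lemma 13.** *If the law $\nu$ of the conductances has bounded support, then $|\Lambda_n|^{-1}\mathbb E E_n\to\sigma(\nu)$.*

*Proof.* The set $\mathbb B_n\setminus\mathbb B(\Lambda_n)$ has $o(n^d)$ edges. The upper bound follows by testing with $u(x)=x_1+\phi(\tau_xc)\mathbf 1_{\Lambda_n}(x)$.

For the lower bound, consider the random vectors

$$\Big(\sqrt{c_{(0,e_k)}}\,(\mathbf 1_{k=1}+\phi\circ\tau_{e_k}-\phi)\Big)_{k\le d},$$

with $\phi$ as in (1). Let $\psi$ be the element of least norm in their $L^2$ closure, so that $\mathbb E|\psi|^2=\sigma(\nu)$. Extend $\psi$ to a stationary edge field and put $J_e=\sqrt{c_e}\,\psi_e$. The orthogonality relations for $\psi$ show that $J$ is almost surely divergence-free and that $\mathbb EJ_{(0,e_1)}=\sigma(\nu)$.

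Use $c_e(\nabla_eu)^2\ge2J_e\nabla_eu-\psi_e^2$ on $\mathbb B(\Lambda_n)$, and $(\nabla_eu)^2\ge2J_e\nabla_eu-J_e^2$ on the other edges. For admissible $u$ we have $\sum_{e\in\mathbb B_n}J_e\nabla_e(u-x_1)=0$. Taking expectations gives

$$\mathbb EE_n\ge2\sigma(\nu)|\Lambda_n|-\sigma(\nu)|\Lambda_n|-o(n^d).\qquad∎$$

*Proof of Theorem 2.* Fix $\mu,\alpha,M$ as in Section 3. For $N\ge M$ and a complex probability $\nu$ on $[0,\infty]$, set

$$f_{n,N}(\nu)=\frac1{|\Lambda_n|}\int E_n(c\wedge N)\,\nu^{\otimes\mathbb B(\Lambda_n)}(dc).$$

This is a continuous polynomial in $\nu$. We claim that there are $r>0$ and $n_0$ such that

$$\operatorname{Re}f_{n,N}\ge0\ \text{ on }\mathcal N(\mu,r)\qquad\text{for all }n\ge n_0\text{ and }N\ge M.\tag{9}$$

*Step 1: blocks.* Let $\ell=25L$, with $L$ to be chosen in Step 3, and let $C_i=\ell i+\{0,\dots,\ell-1\}^d$ for $i\in\mathbb Z^d$. Let $\omega_i$ be the family of conductances of the edges $(x,x+e_k)\in\mathbb B(\Lambda_n)$ with $x\in C_i$. Let $I$ be the set of $i$ for which there is such an edge, and let $P_i$ be the law of $\omega_i$ under $\mu$.

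Let $\mathcal B_i$ be the event that some vertex of $C_i$ is not good for $\hat c$. It depends only on the $\omega_{i'}$ with $|i'-i|_\infty\le1$. We apply Theorem 5 to $F=E_n(c\wedge N)$, with

$$K=8\,\frac M\alpha\,d^2(5\ell)^{2d}.$$

*Step 2: hypothesis (b).* Let $\omega^0$ and $X_1,\dots,X_k$ be as in (b). Let $c^0$ be the conductances given by $\omega^0$, truncated at $N$ and extended by $1$. Every vertex is good for $c^0$.

Let $D_j$ be the union of the cubes $C_i$ with $i$ within $\ell^\infty$ distance $1$ of $X_j$, and let $\mathcal E_j=\mathbb B(D_j^{25L})$. The sets $\mathcal E_j$ are disjoint, and $|\mathcal E_j|\le d(5\ell)^d|X_j|$. They lie in $\mathbb B(\Lambda_n')$ if $\sqrt n\ge3\ell$. Each value $s$ of $\omega_{X_j}$ gives truncated conductances $c^s$ on $\mathcal E_j$, which agree with $c^0$ outside $\mathbb B(D_j)$.

Let $\mathcal E_0=\mathbb B_n\setminus\bigcup_j\mathcal E_j$, and define

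$$H_0=\mathbb R^{\mathcal E_0},\qquad H_j=\{\nabla u|_{\mathcal E_j}:u\in\mathbb R^{\mathbb Z^d}\},\qquad g=\nabla x_1,\qquad V=\{\nabla v:v=0\text{ outside }\Lambda_n'\}.$$

Let $V_j$ be the subspace of elements of $V$ that vanish outside $\mathcal E_j$. Define nonnegative quadratic forms by

$$q_0(f)=\sum_{e\in\mathcal E_0}c^0_ef_e^2,\qquad q_j^s(f)=\min_{h\in V_j}\sum_{e\in\mathcal E_j}c_e^s(f_e+h_e)^2.$$

The spaces $V_j$ lie in $V$ and have disjoint supports, so the additional minimizations do not change the global minimum. That is,

$$F=\inf_{f\in g+V}\Big(q_0(f_0)+\sum_jq_j^{s_j}(f_j)\Big).$$

To compare the forms, fix $f\in H_j$ and two values $s,s'$. Take $h\in V_j$ attaining $q_j^{s'}(f)$, and write $f+h=\nabla u|_{\mathcal E_j}$. Let $w$ be given by Lemma 12 for $c^0$, $D_j$ and $u$.

The gradient of $w-u$ vanishes outside $\mathcal E_j$. In particular $w-u$ is constant on the connected set $\mathbb Z^d\setminus\Lambda'_n$, so $\nabla(w-u)\in V_j$. Since $\nabla w=0$ on $\mathbb B(D_j)$, we obtain

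$$q_j^s(f)\le\sum_{\mathcal E_j}c_e^s(\nabla_ew)^2=\sum_{\mathcal E_j}c_e^0(\nabla_ew)^2\le K_j\sum_{\mathcal E_j\setminus\mathbb B(D_j)}c_e^0(\nabla_eu)^2\le K_j\,q_j^{s'}(f),$$

where $K_j=1+(M/\alpha)|\mathcal E_j|^2\le K^{|X_j|}$. This proves (b).

*Step 3: hypothesis (a).* By (4), the threshold $(\varepsilon/m)^m$ is a constant times a fixed negative power of $L$. By Lemma 11, $\sup_{i,n}P(\mathcal B_i)$ decays faster than any power of $L$. So we can fix $L$, independently of $n$ and $N$, such that (a) holds.

Choose $r>0$ with $(1+r)^{d\ell^d}-1\le\varepsilon$. For $\nu\in\mathcal N(\mu,r)$ and $j\le d\ell^d$, we have

$$\|\nu^{\otimes j}-\mu^{\otimes j}\|\le(1+r)^j-1\le\varepsilon.$$

Theorem 5 now gives (9).

*Step 4: limits.* For a probability measure $\nu$, Lemma 13 gives $\lim_N\lim_nf_{n,N}(\nu)=\sigma(\nu)\in[0,\infty]$. By (6) and (9),

$$\tfrac12\sigma(\mu)\le\sigma(\nu)\le\tfrac32\sigma(\mu)\qquad\text{if }\|\nu-\mu\|\le r/5.$$

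So the sets $\{\sigma=0\}$, $\{0<\sigma<\infty\}$ and $\{\sigma=\infty\}$ are all relatively open in the set of laws satisfying (2). That set is convex and contains $\delta_1$, for which $\sigma=1$. Hence $0<\sigma(\mu)<\infty$.

By (6), $\sigma$ is then finite at every probability measure in $\mathcal N(\mu,r)$. Apply Lemma 9 first as $n\to\infty$ and then as $N\to\infty$. The limit is the required holomorphic extension. ∎

*Proof of Theorem 1.* Apply Theorem 2 along the complex line $z\mapsto(1-z)\delta_0+z\delta_1$. This proves the statement about $\sigma(p)$.

The limiting covariance of the variable-speed walk is $2\sigma(p)\theta(p)^{-1}\mathrm{Id}$, by the Einstein relation (see [GZ, §1.2]). The function $\theta$ is positive on $(p_c,1]$, and it is analytic there by [GP]. ∎

## 5. Proof of Theorems 3 and 4

Fix $\xi\in\mathbb R^d$. By polarization, it suffices to treat $\xi\cdot A_{\rm hom}\xi$. For a stationary ergodic field with values in $\mathcal M_\lambda$, the classical cell formula [DM] reads

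$$\xi\cdot A_{\rm hom}\xi=\lim_{n\to\infty}n^{-d}\,\mathbb E\,\mathsf E_n(a),\qquad\mathsf E_n(a)=\min_{v\in H_0^1((0,n)^d)}\int_{(0,n)^d}(\xi+\nabla v)\cdot a(\xi+\nabla v).\tag{10}$$

Both proofs use the following observation.

**(∗)** Suppose that $O_1,\dots,O_k$ are disjoint measurable sets, that $a|_{O_j}$ depends only on a variable $s_j$, and that $a$ is fixed elsewhere. Then $\mathsf E_n(a)$ is an energy with all contrasts equal to $1/\lambda$. Indeed, take $H_j=L^2(O_j\cap(0,n)^d;\mathbb R^d)$ and $q_j^{s_j}(f)=\int f\cdot af$.

*Proof of Theorem 3.* Let $\omega_i$ be the restriction of $\mathcal X$ to the cube $i+[0,1)^d$, for $i\in I=\{-1,\dots,n\}^d$. At intensity $\rho$, its law is $Q_\rho$, where

$$Q_z=\sum_{k\ge0}e^{-z}\frac{z^k}{k!}\,\Gamma_k$$

and $\Gamma_k$ is the law of $k$ independent uniform marked points in the cube. This formula defines a complex probability that is entire in $z$.

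The norm $\|Q_z-Q_\rho\|$ is the $\ell^1$ norm of the Taylor coefficients in $t$ of $e^{\rho(t-1)}\big(e^{(z-\rho)(t-1)}-1\big)$. Hence

$$\|Q_z-Q_\rho\|\le e^{2|z-\rho|}-1\qquad\text{for all }\rho\ge0.$$

Condition on $\zeta$, and apply Theorem 5 to $F=\mathsf E_n(a)$ with $K=1/\lambda$ and all $\mathcal B_x$ empty. Hypothesis (b) follows from (∗), with $O_j$ the union of the unit cubes whose index is within distance $1$ of $X_j$.

After averaging over $\zeta$, we find that $n^{-d}\mathbb E\,\mathsf E_n$ extends to an entire function of the intensity. Its real part is nonnegative within distance $r=\frac12\log(1+\varepsilon)$ of $[0,\infty)$. By (3) and (10), these functions are locally uniformly bounded on that region and converge on $[0,\infty)$. Vitali's theorem concludes the proof. ∎

*Proof of Theorem 4.* We use Theorem 5 in dimension $d+1$, with $K=1/\lambda$ and the corresponding constants $m$ and $\varepsilon$.

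*Blocks.* The block $(x,t)\in\mathbb Z^{d+1}$ consists of the sites $RLx+\{0,\dots,RL-1\}^d$ and the times $tL,\dots,(t+1)L-1$. Its *output* is the configuration on these sites at time $(t+1)L$. The output is a function of the outputs of the blocks $(x',t-1)$ and of the noise in the blocks $(x',t)$, for $|x'-x|_\infty\le1$.

Call the block *bad* if, for the given noise, its output is a nonconstant function of the configuration at time $tL$. This has probability at most $(RL)^d\gamma_\pi(L)$. Fix $L$ such that this bound is less than $(\varepsilon/m)^m$, and hence less than $3^{-d}$.

*The stationary law.* A *chain* is a sequence of bad blocks $(x_1,-1),(x_2,-2),\dots$ with $|x_{l+1}-x_l|_\infty\le1$. Blocks in different time layers are bad independently. For noise laws near $\pi$, the probability of being bad is still less than $3^{-d}$. So, almost surely, the chains starting at any given block have bounded length.

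Consequently, if the dynamics is started at time $-kL$, each spin at time $0$ stabilizes as $k\to\infty$, to a value that does not depend on the initial configuration. This is coupling from the past. The law of the limit is the unique stationary law. It is ergodic under translations because it is a factor of the noise.

*Positivity.* Fix $n$ and $k$. Start from a constant configuration at time $-kL$, and let $F=\mathsf E_n(a)$ for the medium at time $0$.

Let $J$ consist of the blocks in layer $-1$ whose sites meet $[0,n)^d$, together with all blocks obtained from these by steps $(x,t)\to(x',t-1)$ with $|x'-x|_\infty\le1$, down to layer $-k$. Let $I$ be the $1$-neighbourhood of $J$, and let $\omega_i$ be the noise in block $i$. For $i\in J$, let $\mathcal B_i$ be the event that block $i$ is bad; for other $i$, let it be empty. Then (a) holds.

To check (b), change $\omega^0$ on sets $X_j$ at mutual distance greater than $10$. A block of $J$ at distance greater than $1$ from all the $X_j$ is still not bad, and its output is unchanged. A chain that starts in $J$ within distance $1$ of $X_j$ therefore stays within distance $1$ of $X_j$. So the output of a block of $J$ in layer $-1$ within distance $1$ of $X_j$ is determined by the noise within distance $3$ of $X_j$. It thus depends only on $\omega_{X_j}$ and on frozen coordinates. Now (∗) gives (b).

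Choose $r>0$ such that $(1+r)^{L(RL)^d}-1\le\varepsilon$, and small enough for the construction of the stationary law above. By Theorem 5, the expectation of $F$, which is a polynomial in the noise law, has nonnegative real part on $\mathcal N(\pi,r)$ for all $n$ and $k$. Apply Lemma 9 as $k\to\infty$, and then as $n\to\infty$ using (10). This proves the first assertion.

*The Ising model.* Activate each site with probability $1/2$, and perform a heat-bath update at each active site that has no active neighbour. The noise at a site consists of the activation bit and an independent threshold $W\in\{-2d,\dots,2d+1\}$, with

$$\mathbb P(W\le j)=(1+e^{-2\beta j})^{-1}\qquad(|j|\le2d).$$

An updated spin becomes $+1$ exactly when $W$ is at most the sum of the neighbouring spins. The noise law is analytic in $\beta$, and the Gibbs measure is stationary. For $\beta<\beta_c$, the probability $\gamma_\pi(L)$ decays exponentially. This is a theorem of van den Berg and Steif [BS], based on work of Martinelli and Olivieri; see [Sp, §2.1] for this formulation. The first assertion therefore applies at every $\beta\in[0,\beta_c)$. ∎
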